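\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\sC{\mathscr C}\def\sR{\mathscr R}
\def\ep{\varepsilon}
\def\Int{\operatorname{int}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\begin{document}
\title{Rationally Convex Surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\C^2$ contains a rationally convex two-sphere. More generally, every compact subset of $\C^2$ of dimension at most two is carried by a homeomorphism of $\C^2$, arbitrarily close to the identity, onto a set on which the rational functions are dense in the continuous functions. The condition on the dimension is necessary. The proof rests on Freedman's theory of topological four-manifolds.
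\end{abstract}

\maketitle

\section{Introduction.}

Our principal aim is to prove the following.

\begin{theorem}\label{surfaces}
Every compact surface $S$ is homeomorphic to a rationally convex subset $\Sigma$ of $\C^2$ that satisfies $\sR(\Sigma)=\sC(\Sigma)$. The set $\Sigma$ can be obtained from any given smooth copy of $S$ in $\C^2$ by a homeomorphism of $\C^2$ that is uniformly as close to the identity as desired. In particular, there is a rationally convex two-sphere in $\C^2$.
\end{theorem}

A compact set $X\subset\C^2$ is \emph{rationally convex} if each point outside it lies on an algebraic curve that misses it. The algebra $\sR(X)$ is the closure in $\sC(X)$ of the quotients $p/q$ of polynomials with $q$ zero-free on $X$. The equality $\sR(X)=\sC(X)$ implies that $X$ is rationally convex; see \cite[Chapter 1]{Stout}.

Izzo and Stout \cite{IS} embedded every compact surface in $\C^3$, both as a polynomially convex set and as a set whose polynomially convex hull is nontrivial but contains no analytic disc. They asked how far the ambient dimension can be lowered in results of this kind, what can happen in $\C^2$, and when rational convexity can be had. For progress on manifolds of higher dimension see \cite{GS}.

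In $\C^2$ no closed surface is polynomially convex \cite[Section 2.3]{Stout}, so rational convexity is the most that can be hoped for. Duval \cite{Duval} and Duval and Sibony \cite{DS} showed that a totally real closed surface is rationally convex exactly when it is Lagrangian for some K\"ahler form. Using the singular Lagrangian surfaces of Givental and of Nemirovski and Siegel \cite{NS}, Shafikov and Sukhov \cite{SS} obtained a topological embedding with $\sR(\Sigma)=\sC(\Sigma)$ for every closed surface except the sphere and the real projective plane. To our knowledge these two cases have remained open, even as regards rational convexity alone.

Smooth methods meet real obstructions here. No disc bundle over either surface occurs in $\C^2$ as a rationally convex, strictly pseudoconvex domain \cite{NS}. A smooth two-sphere in $\C^2$ is homologous to zero in each of its Stein neighborhoods \cite{Nem}, so it is never rationally convex. Gompf \cite{Gompf1,Gompf2} discovered that the second obstruction disappears in the topological category: every tame two-complex in a complex surface can be moved slightly so as to have a basis of Stein neighborhoods. His theorem is the closest precedent for ours. It concerns small neighborhoods of the set, whereas rational convexity requires global algebraic curves.

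The spheres of Theorem~\ref{surfaces} have nontrivial polynomially convex hulls, but attached Riemann surfaces do not account for any part of these hulls.

\begin{corollary}\label{novariety}
There is a two-sphere $\Sigma\subset\C^2$ such that $\C^2\setminus\Sigma$ has no nonempty, bounded, purely one-dimensional analytic subvariety. Moreover, a continuous map of the closed unit disc into $\C^2$ that is holomorphic in the interior and takes the boundary into $\Sigma$ is constant.
\end{corollary}

The proof of Theorem~\ref{surfaces} uses nothing about $S$ but its dimension. Call a homeomorphism of $\C^2$ onto itself a \emph{$\delta$-homeomorphism} if it moves no point by more than $\delta$. By dimension we always mean topological dimension.

\begin{theorem}\label{compacta}
For a compact set $X\subset\C^2$ the following are equivalent.

\noindent(i) $\dim X\leq 2$.

\noindent(ii) For every $\delta>0$ there is a $\delta$-homeomorphism $h$ with $\sR(h(X))=\sC(h(X))$.

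\noindent(iii) $X$ is homeomorphic to a set $X'\subset\C^2$ with $\sR(X')=\sC(X')$.
\end{theorem}

No tameness is assumed. The theorem determines the spaces that have two rational generators: \emph{for a compact Hausdorff space $X$, there are $f_1,f_2\in\sC(X)$ such that the quotients $p(f_1,f_2)/q(f_1,f_2)$ with zero-free denominator are dense in $\sC(X)$ if and only if $X$ embeds in $\R^4$ and $\dim X\leq2$.}

We deduce Theorem~\ref{compacta} from a statement about a single curve. Let $z,w$ be the coordinates on $\C^2$, and put $\Lambda=\Z+i\Z$. A set or function on $\C^2$ is \emph{periodic} if it is invariant under translation by $\Lambda^2$.

\begin{theorem}\label{curve}
There are an integer $m>0$ and an entire function $\Theta$ on $\C^2$, whose zero set $V$ is a smooth periodic curve, with these properties:

\noindent(i) The functions $\Theta_z/\Theta-m\pi\bar z$ and $\Theta_w/\Theta-m\pi\bar w$ are periodic.

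\noindent(ii) If $X\subset\C^2$ is compact, $\dim X\leq2$, and $\delta>0$, then there are an $\ep\in(0,\delta)$ and a $\delta$-homeomorphism $h$ such that $h(X)$ is disjoint from $\ep V$.
\end{theorem}

Part (ii) comes from a count. A surface that avoids $X$ can be made from $\ep V$ by small motions and the addition of tubes, and the number of tubes needed is of order $\ep^{-2}$. On the other hand, in any fixed cube the curve $\ep V$ has on the order of $\ep^{-4}$ handles that are topologically superfluous. A small homeomorphism turns some of them into the required tubes.

That algebraic curves have such superfluous handles is an observation of Rudolph \cite{Ru84}, based on Freedman's disc theorem. We use it together with a theorem of Conway and Powell \cite{CP}. Finding tubes inside a three-manifold bounded by a surface, and comparing tubes by means of the fundamental group, are ideas from the theory of knotted surfaces; see Hosokawa and Kawauchi \cite{HK} and Boyle \cite{Boyle}.

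The next two sections collect the topology that will be needed.

\section{Preliminaries on Dimension.}

We use two standard facts. For the first see \cite[Chapter IV]{HW}. The second follows from general position and the isotopy extension theorem.

\noindent(D) A closed subset of dimension at most two in a connected open subset of $\C^2$ is nowhere dense and does not disconnect it.

\noindent(G) The fundamental group of a smooth four-manifold is unchanged by the removal of a closed one-dimensional submanifold. If two smooth embedded arcs in a four-manifold coincide near their ends and are homotopic relative to these end portions, then a compactly supported ambient isotopy that is stationary near the ends carries one to the other.

\begin{lemma}\label{graph}
Let $X\subset\C^2$ be compact with $\dim X\leq2$, and let $\Gamma\subset\C^2$ be a finite graph with smooth edges. For each $\delta>0$ there is a $\delta$-homeomorphism $h$ with $h(X)\cap\Gamma=\varnothing$.
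\end{lemma}

\noindent{\bf Proof.} Subdivide $\Gamma$ into edges of diameter less than $\delta/4$. As $X$ is nowhere dense, a translation through less than $\delta/2$ moves it off the vertices. The part of $X$ on each edge then lies in a compact subarc of the open edge. Enclose these subarcs in mutually disjoint open tubular neighborhoods $U$, each diffeomorphic to a ball, of diameter less than $\delta/2$, and meeting $\Gamma$ in a slightly longer subarc. By (D) there is a smooth arc in $U\setminus X$ that coincides with $\Gamma\cap U$ near its ends. By (G) a diffeomorphism supported in $U$ carries this arc to $\Gamma\cap U$, and so carries $X\cap U$ off $\Gamma$. \qed

The lemma applies also to graphs that are locally finite in a neighborhood of $X$, since only finitely many edges then matter.

\section{Preliminaries on Surfaces in Four-Space.}

In Sections 3 to 6, surfaces are oriented, locally flat, and properly embedded.

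A \emph{one-handle} on a surface $F$ is a solid cylinder that has a neighborhood with smooth coordinates $(s,x,y)\in\R\times\R^2\times\R$ in which the cylinder is $\{|s|\leq1,\ |x|\leq1,\ y=0\}$ and $F$ is $\{s=\pm1,\ y=0\}$. Its two end discs are its \emph{feet}, and its axis is its \emph{core}. To \emph{attach} the handle is to replace the feet by the lateral annulus. We always require that the orientation of $F$ extend over this annulus. Corners are rounded when smoothness is needed.

By contracting in the variable $x$ we can \emph{thin} a handle, that is, carry it into any given neighborhood of its core. This is done by a diffeomorphism that preserves $F$ and is supported as near the handle as we please.

A \emph{zero-handle} is a smooth three-ball disjoint from $F$. To attach it is to add its boundary sphere to $F$.

\noindent(H) Attaching a one-handle replaces the fundamental group of the complement of the surface by a quotient of that group.

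\noindent Indeed, in a four-ball about the handle, two parallel discs are replaced by an unknotted annulus. The group of the link in the boundary sphere maps isomorphically to the group of the complement of the discs and onto the group of the complement of the annulus. Thus (H) follows from van Kampen's theorem.

A \emph{$\Z$-surface} in a closed four-ball $B$ is a compact connected surface $F$, with boundary a knot in $\partial B$, such that $\pi_1(B\setminus F)=\Z$. The group is then generated by a meridian of $F$. By (H) and Alexander duality, attaching a one-handle to a $\Z$-surface gives a $\Z$-surface. It is also well known that a connected Seifert surface in $\partial B$, pushed into $B$, has complement with group $\Z$.

The following theorem is all that we need from the theory of topological four-manifolds. Part (a) is due to Freedman \cite[Theorem 11.7B]{FQ}, and part (b) to Conway and Powell \cite[Theorem 1.2]{CP}.

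\begin{theorem}\label{top}
Let $K\subset\partial B$ be a knot with Alexander polynomial one.

\noindent(a) $K$ bounds a $\Z$-surface of genus zero in $B$.

\noindent(b) If two $\Z$-surfaces in $B$ with boundary $K$ have the same genus $g\geq3$, then a homeomorphism of $B$ that is the identity on $\partial B$ carries one onto the other.
\end{theorem}

Let $F$ be a smooth surface in $\C^2$. A smooth closed four-ball $B$, with $\partial B$ transverse to $F$, is a \emph{reservoir} for $F$ if $F\cap B$ is a $\Z$-surface of genus three whose boundary has Alexander polynomial one.

Given a reservoir $B$, remove from it a collar in which $F$ is a product, and call what remains the \emph{inner ball} $B'$. By Theorem~\ref{top}(a), the knot $F\cap\partial B'$ bounds a $\Z$-surface of genus zero in $B'$, which we can take to agree with $F$ near $\partial B'$. Attach two one-handles to it in $\Int B'$, and substitute the resulting $\Z$-surface of genus two for $F\cap B'$. We say that the new surface $F^\flat\subset\C^2$ is obtained by \emph{drawing on} $B$. It need not be smooth inside $B'$.

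\begin{lemma}\label{refill}
If any one-handle contained in $\Int B$ is attached to $F^\flat$, the result is carried onto $F$ by a homeomorphism of $\C^2$ supported in $B$.
\end{lemma}

\noindent{\bf Proof.} The two surfaces agree outside $B$, and each meets $B$ in a $\Z$-surface of genus three. Apply Theorem~\ref{top}(b). \qed

To use this lemma we must be able to move handles into reservoirs. A \emph{cord} on a surface is a smooth arc that meets the surface only at its two ends and is not tangent to it there. When reservoirs have been drawn on, the ends are required to lie outside their inner balls. We say that $F$ is \emph{cyclic in} a connected open set $Q$ if $F\cap Q$ is connected and $\pi_1(Q\setminus F)$ is generated by a meridian.

\begin{lemma}\label{cords}
Let the smooth surface $F$ be cyclic in $Q$. Let $F^\flat$ be obtained by drawing on finitely many disjoint reservoirs, each contained in $Q$ or disjoint from $\overline Q$, and let $B\subset Q$ be one of them. Suppose that finitely many disjoint cords on $F^\flat$ are given and that one of them, $\gamma$, lies in $Q$. Then there is a diffeomorphism with compact support in $Q$ that preserves the oriented surface $F^\flat$, fixes the other cords, and carries $\gamma$ to a cord in $\Int B$.
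\end{lemma}

\noindent{\bf Proof.} For each inner ball $B'$, the maps from $\pi_1(\partial B'\setminus F)$ to $\pi_1(B'\setminus F)$ and to $\pi_1(B'\setminus F^\flat)$ are both the abelianization. By van Kampen's theorem, $F^\flat$ is cyclic in $Q$.

The part of $F\cap Q$ outside the inner balls is connected, because each piece removed has connected boundary. Slide the ends of $\gamma$ into $\Int B\setminus B'$ along paths in this part that avoid all other ends of cords. This can be done by an ambient isotopy that preserves $F^\flat$ and is supported so near the paths that the other cords stay fixed.

Two short end segments of $\gamma$ now lie in $\Int B$. Join their free ends by a path in $\Int B\setminus F^\flat$. This path differs from the middle part of $\gamma$ by an element of $\pi_1(Q\setminus F^\flat)$, hence by a power of a meridian. After inserting a suitable number of meridians in $\Int B$, we may suppose the two to be homotopic in $Q\setminus F^\flat$. By general position the new path, together with the end segments, can be taken to be a cord $\gamma'$ disjoint from the other cords. Now (G), applied in the complement in $Q$ of $F^\flat$ and the other cords, carries $\gamma$ to $\gamma'$. This complement is an open subset of $\C^2$, so the possible nonsmoothness of $F^\flat$ does not matter. \qed

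\section{A Periodic Curve.}

\begin{lemma}\label{milnor}
For some integer $d$ and some $c\neq0$, the curve $z^d+w^d=c$ is transverse to the unit sphere and has a reservoir in the open unit ball.
\end{lemma}

\noindent{\bf Proof.} For small $c\ne0$ the part of the curve in the closed unit ball is a Milnor fiber. It is ambient isotopic in the ball to the surface obtained by pushing in the fiber surface $\Pi_d\subset S^3$ of the $(d,d)$ torus link \cite[\S5]{Milnor}.

The pretzel knot $(-3,5,7)$ has Alexander polynomial one and bounds a quasipositive Seifert surface of genus one \cite{Ru93}. The boundary connected sum of three copies of this surface is again quasipositive. By \cite{Ru92}, every quasipositive surface is isotopic in $S^3$ to a subsurface of some $\Pi_d$. Hence for some $d$ the interior of $\Pi_d$ contains a connected surface $\Pi$ of genus three whose boundary is a knot with Alexander polynomial one.

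Push $\Pi_d$ radially into the ball so that it crosses the sphere of radius $1/2$ transversely along $\partial\Pi$, with exactly $\Pi$ inside. The ball of radius $1/2$ then meets the surface in a pushed-in copy of $\Pi$, so it is a reservoir. \qed

Put $m=d+2$, and fix distinct points $a_1,\dots,a_m$ in the open square with vertices $0,1,1+i,i$. Set
$$A_*=\{a_1,\dots,a_m\}+\Lambda,\qquad G_*=(A_*\times\C)\cup(\C\times A_*).$$
Thus $G_*$ is a grid of complex lines with nodes at the points of $A_*\times A_*$. For $\rho>0$, a \emph{$\rho$-block} is a product of two open squares in $\C$ with vertices in $\rho\Lambda$ and sides parallel to the axes. If both squares have side $\rho$, the block is a \emph{$\rho$-cell}.

\begin{lemma}\label{periodic}
There is an entire function $\Theta$ that satisfies Theorem~\ref{curve}(i) and whose zero set $V$ is a smooth periodic curve. Moreover, a diffeomorphism of $\C^2$ that commutes with the translations by $\Lambda^2$ carries $V$ to a surface $V_*$ with these properties:

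\noindent(a) $V_*$ coincides, as an oriented surface, with $G_*$ outside a periodic family of small disjoint closed balls about the nodes, each contained in a $1$-cell.

\noindent(b) $V_*$ is cyclic in every $1$-block.

\noindent(c) $V_*$ has a reservoir whose translates by $\Lambda^2$ are mutually disjoint.
\end{lemma}

\noindent{\bf Proof.} Let $\sigma$ and $\zeta=\sigma'/\sigma$ be the Weierstrass functions of $\Lambda$, and put $\theta(z)=\prod_j\sigma(z-a_j)$. The entire functions whose quotient by $\theta$ is elliptic are the sections of a line bundle of degree $m$ on $\C/\Lambda$. Let $\mathcal T$ be the span of the products $\alpha(z)\beta(w)$ of such functions. It is the space of sections of a very ample line bundle on the torus $T=\C^2/\Lambda^2$. For the square lattice, $\zeta(z+1)=\zeta(z)+\pi$ and $\zeta(z+i)=\zeta(z)-\pi i$, so $\zeta(z)-\pi\bar z$ is $\Lambda$-periodic. Therefore every nonzero element of $\mathcal T$ satisfies Theorem~\ref{curve}(i).

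By Bertini's theorem, the sections that vanish transversely form a nonempty Zariski open subset $\mathcal T^\circ$ of $\mathcal T$. This set is connected, so the zero sets in $T$ of any two of its elements are ambient isotopic. An ambient isotopy of $T$ lifts to diffeomorphisms of $\C^2$ that commute with $\Lambda^2$.

Choose $\Theta_1\in\mathcal T^\circ$ that vanishes at no node of $G_*$, and put
$$\Theta(z,w)=\theta(z)\theta(w)-\eta\,\Theta_1(z,w)$$
with $\eta\neq0$ small. Then $\Theta\in\mathcal T^\circ$. Near a node, $z'=\theta(z)$ and $w'=\theta(w)/\Theta_1$ are coordinates in which $V$ is $\{z'w'=\eta\}$. Away from the nodes, $V$ is a small normal displacement of $G_*$. An isotopy of $T$ therefore carries $V$ to a surface $V_*$ that satisfies (a) and that meets each of the small balls in a copy of the annulus $\{z'w'=\eta\}$. The complement of this annulus in the ball has group $\Z$, and the meridians of the two lines both represent the generator.

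Let $Q=Q_1\times Q_2$ be a $1$-block. In $V_*\cap Q$ every vertical sheet is joined to every horizontal sheet by an annulus, so $V_*\cap Q$ is connected. The group of $Q\setminus G_*=(Q_1\setminus A_*)\times(Q_2\setminus A_*)$ is the product of two free groups, generated by meridians $x_i$ of the vertical lines and $y_j$ of the horizontal lines. Removing the small balls does not change this group. By van Kampen's theorem, putting back the complements of the annuli imposes the relations $x_i=y_j$ for all $i$ and $j$. This proves (b).

As $m=d+2$, the Riemann--Roch theorem provides sections on $\C/\Lambda$ with expansions $\alpha(z)=1+O(z^{d+1})$ and $\beta(z)=z^d+O(z^{d+1})$ at the origin. Put
$$\Xi_r(z,w)=\beta(z)\alpha(w)+\alpha(z)\beta(w)-cr^d\alpha(z)\alpha(w).$$
Then $r^{-d}\,\Xi_r(rz,rw)\to z^d+w^d-c$ locally uniformly as $r\to0^+$. By Lemma~\ref{milnor}, for small $r$ the zero set of $\Xi_r$ has a reservoir in the ball of radius $r$. So does the zero set of a nearby element of $\mathcal T^\circ$. An isotopy of $T$ carries this zero set to $V_*/\Lambda^2$, and it carries the reservoir to an embedded ball in $T$. Any lift of that ball to $\C^2$ satisfies (c). \qed

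\section{The Proof of Theorem~\ref{curve}. Attaching Tubes.}

It remains to prove part (ii) of Theorem~\ref{curve}. Fix a compact set $X$ with $\dim X\leq2$ and a number $\rho>0$. In this section and the next, cells and blocks are $\rho$-cells and $\rho$-blocks. The symbol $O(\rho)$ denotes a quantity bounded by an \emph{absolute} constant times $\rho$.

\begin{lemma}\label{tubes}
There are integers $\nu$ and $n_0$ such that the following holds for all large integers $n$, with $\ep=\rho/n$. There are a compact set $X_1$ and a smooth surface $V_1$, the images of $X$ and $\ep V$ under two $O(\rho)$-homeomorphisms, such that:

\noindent(a) $V_1$ is cyclic in every block.

\noindent(b) Every cell contains at least $(n-n_0)^4$ disjoint reservoirs for $V_1$ that miss $X_1$.

\noindent(c) There are at most $\nu mn^2$ disjoint one-handles on $V_1$, each of diameter $O(\rho)$ and disjoint from these reservoirs, whose attachment produces a surface disjoint from $X_1$.
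\end{lemma}

\noindent{\bf Proof.} There are five steps. All choices in the first two are made before $n$ is chosen.

\emph{Step 1. A three-manifold bounded by a coarse grid.} Let $A=\rho(\Lambda+\frac{1+i}2)$, so that $A\times A$ is the set of centers of the cells. Let $L\subset\C$ be the union of the horizontal and vertical real lines through the points of $A$. Put
$$G=(A\times\C)\cup(\C\times A),\qquad \Gamma=(A\times L)\cup(L\times A).$$
Then $\Gamma$ is a graph that contains the nodes of $G$, and $G\setminus\Gamma$ is a disjoint union of open squares. By Lemma~\ref{graph} we may suppose, after applying a $\rho$-homeomorphism to $X$, that $X$ misses $\Gamma$. Let $W$ be a bounded open neighborhood of $X$ with $\overline W\cap\Gamma=\varnothing$. Choose $r\in(0,\rho/4)$ so small that the closed bidiscs of radius $2r$ about the centers of the cells miss $\overline W$. Let $D$ be the union of the concentric closed bidiscs of radius $r$.

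There is a smooth function $\varphi:\C^2\to\C$ whose zeros in $\overline W$ are the points of $G\cap\overline W$ and that, for each $a\in A$, equals $z-a$ near $\overline W\cap\{z=a\}$ and $w-a$ near $\overline W\cap\{w=a\}$. To obtain it, start with $P(z)P(w)$, where the polynomial $P$ has simple zeros at the points of $A$ in a large disc and no other zeros. The set $G\cap\overline W$ lies in finitely many disjoint closed squares in $G\setminus\Gamma$. Near such a square in $\{z=a\}$ we can write $P(z)P(w)=(z-a)e^g$. Multiply by $e^{-\chi g}$, where $\chi$ is a cutoff function equal to one near the square, and treat the other squares likewise.

By Sard's theorem, $\varphi/|\varphi|$ has a regular value $u$ on $W\setminus G$. Put $\psi=\varphi/u$ and, for real $t$,
$$Y_t=\{x\in W:\im\psi(x)=t,\ \re\psi(x)\geq0\},\qquad G_t=G+(iut,iut).$$
The set $Y_0$ is a smooth three-manifold, closed in $W$, with boundary $G\cap W$, and $d\im\psi\neq0$ along it. For small $t$,
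\begin{equation}\label{level}
\{x\in W:\psi(x)=it\}=G_t\cap W.
\end{equation}

\emph{Step 2. Enclosing $X\cap Y_t$ in handles.} Take a smooth triangulation of $Y_0$ with simplices of diameter less than $\rho/2$. Use Lemma~\ref{graph} again to move $X$ off its one-skeleton, by a $\rho$-homeomorphism so small that $X$ stays in $W$. Remove from $Y_0$ an open regular neighborhood of the one-skeleton whose closure misses $X$. What is left is a union of zero-handles, one in each three-simplex, and one-handles, one for each two-simplex. The one-handle for an interior two-simplex joins the two adjacent zero-handles. The one-handle for a boundary two-simplex joins the adjacent zero-handle to $\partial Y_0$. All these handles have diameter less than $\rho$.

Let $N$ be the union of the handles that meet $X$ and of the zero-handles at the ends of the one-handles among them. Then $N$ is compact, and its interior relative to $Y_0$ contains $X\cap Y_0$. Let $\nu$ be the number of one-handles in $N$.

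Let $K$ be the finite union of the three-simplices that meet $N$. Near $K$ choose a vector field $\xi$ with $\xi(\im\psi)=1$, and with $\xi(\re\psi)=0$ near $G$. For small $t$, its flow $\Phi_t$ maps a neighborhood of $K$ in $Y_0$ diffeomorphically onto an open subset of $Y_t$, boundary to boundary. Put $N_t=\Phi_t(N)$.

Fix $t_0\in(0,r)$ so small that for $0\leq t\leq t_0$ this description and \eqref{level} hold, the images under $\Phi_t$ of the simplices of $K$ and of the handles of $N$ have diameter less than $\rho$, and
\begin{equation}\label{inside}
X\cap Y_t\ \text{ lies in the interior of $N_t$ relative to $Y_t$.}
\end{equation}
The last condition can be met by compactness: if $x_l\in X\cap Y_{s_l}$, $s_l\to0$, and $x_l\to x$, then the points $\Phi_{-s_l}(x_l)$ lie in $Y_0$ and tend to $x\in X\cap Y_0$.

\emph{Step 3. Gathering the curve near the coarse grid.} Now let $n$ be large, $\ep=\rho/n$, and $k=mn^2$. Choose $0<t_1<\dots<t_k<t_0$. By Lemma~\ref{periodic}(c), each cell contains at least $(n-n_0)^4$ disjoint reservoirs for $\ep V_*$, where $n_0$ depends only on $V_*$. We select them in the same way in every cell.

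Each square of side $\rho$ with center $a\in A$ contains $k$ points of $\ep A_*$. Choose an orientation-preserving diffeomorphism $\kappa$ of $\C$ that is the identity near the boundary of every such square and that has the following two properties. It carries the $k$ points to the points $a+iut_j$. And $\kappa\times\kappa$ carries into $D$ all the selected reservoirs and all the small balls about the nodes of $\ep G_*$. To construct $\kappa$, first compress a large compact subset of the open square into the open disc of radius $r$ about $a$, and then rearrange the $k$ points within that disc.

Put $V_1=(\kappa\times\kappa)(\ep V_*)$. The diffeomorphism of Lemma~\ref{periodic} moves points a bounded distance, and $\kappa\times\kappa$ preserves each cell. So for large $n$ the surface $V_1$ is the image of $\ep V$ under a $3\rho$-homeomorphism. Every block is an $\ep$-block and is preserved by $\kappa\times\kappa$, so (a) follows from Lemma~\ref{periodic}(b). The reservoirs now lie in $D$, and
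$$V_1\setminus D=(G_{t_1}\cup\dots\cup G_{t_k})\setminus D.$$
In particular, $V_1\cap W$ is the union of the level sets \eqref{level} for $t=t_1,\dots,t_k$.

\emph{Step 4. Attaching the handles.} The sets $N_{t_j}$ lie in different level sets of $\im\psi$. They are therefore mutually disjoint, and $N_{t_j}$ meets $V_1$ only in those feet of its one-handles that lie on $G_{t_j}$. Attach to $V_1$ the zero-handles and then the one-handles of all the $N_{t_j}$. The resulting surface is the union of $V_1\setminus\bigcup_jN_{t_j}$ and the frontiers of the sets $N_{t_j}$ in $Y_{t_j}$. By \eqref{inside} it misses $X$.

The attachment respects orientations. Indeed, $N_{t_j}$ is cooriented by $d\im\psi$, and $\psi$ is holomorphic near $G_{t_j}\cap W$. So $N_{t_j}$ can be oriented in such a way that the boundary orientation of every foot on $G_{t_j}$ is the complex one. The new surface is then the cycle $V_1-\sum_j\partial N_{t_j}$.

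\emph{Step 5. Cancelling the zero-handles.} Put $N'=\bigcup_jN_{t_j}$. We claim that each zero-handle $b\subset N_{t_j}$ can be joined to $V_1$ by an arc of diameter $O(\rho)$ that misses $X\cup D$ and meets $N'\cup V_1$ only at its ends.

Start with a short arc that leaves $b$ within $Y_{t_j}$ at a boundary point lying in no foot. Choose a cell whose closure meets $b$. Take a second short arc that leaves $V_1$ normally and lies between the bidiscs of radii $r$ and $2r$ in that cell. Let $p$ and $q$ be the free ends of these two arcs, and let $U$ be the open ball of radius $10\rho$ about the center of the cell.

Join $p$ to $q$ by a path near the closed cell that misses $D$. By general position, it meets $N'$ only in finitely many transverse crossings, each in a set $\Phi_{t_l}(\Int\Delta)$ with $\Delta$ a three-simplex of $K$. The points of $\Int\Delta$ near the edges of $\Delta$ do not belong to $N$. We can therefore replace the crossing by a detour that runs in $\Phi_t(\Int\Delta)$, with $t$ just below $t_l$, to such a point, passes the level $t_l$ there, and returns just above that level. These detours lie in $U\cap W$. Thus $p$ and $q$ belong to the same component of the open set $U\setminus(N'\cup D)$. By (D) they can be joined in this component without meeting $X\cup V_1$. This proves the claim.

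By general position the arcs can be taken to be smooth, embedded, and mutually disjoint. Thicken them to thin one-handles. In dimension four the framing of each can be chosen to match the given orientations of $\partial b$ and $V_1$. Attach these handles also, and call the resulting surface $F$. It still misses $X$.

Each zero-handle, together with its new one-handle, is a three-ball of diameter $O(\rho)$ that meets $V_1$ in a disc in its boundary. These balls are mutually disjoint and miss $D$. Pushing $V_1$ across them gives a diffeomorphism $f$, supported in small disjoint neighborhoods of the balls, such that $f(V_1)$ is $V_1$ with the zero-handles and the new one-handles attached. This $f$ is an $O(\rho)$-homeomorphism and is the identity on $D$.

The surface $F$ arises from $f(V_1)$ by attaching the $k\nu$ one-handles of $N'$. Their images under $f^{-1}$ are one-handles on $V_1$ that have diameter $O(\rho)$ and miss $D$. Attaching them to $V_1$ gives $f^{-1}(F)$. Hence (b) and (c) hold with $X_1=f^{-1}(X)$. \qed

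\section{Conclusion of the Proof of Theorem~\ref{curve}.}

In Lemma~\ref{tubes} take $n$ so large that
$$(n-n_0)^4\geq\nu mn^2.$$
Let $H_1,\dots,H_s$ be the handles in part (c) of that lemma. For each $i$ choose a cell $c_i$ whose closure meets $H_i$, and one of the reservoirs $B_i\subset c_i$ of part (b). The inequality allows us to take the $B_i$ all different. Let $V_1^\flat$ be obtained from $V_1$ by drawing on $B_1,\dots,B_s$.

The handles miss the reservoirs, so they are handles on $V_1^\flat$. Let $F^\flat$ be the result of attaching them. The reservoirs miss $X_1$, so
\begin{equation}\label{misses}
F^\flat\cap X_1=\varnothing.
\end{equation}
We shall carry $F^\flat$ onto $V_1$ by an $O(\rho)$-homeomorphism.

There is an absolute constant $M$, an odd integer, such that $H_i$ lies in the block $Q_i$ of side $M\rho$ concentric with $c_i$. Sort the indices into $M^4$ classes according to the position of the center of $c_i$ modulo $M\rho\Lambda^2$. Two blocks with indices in the same class are equal or disjoint.

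The cores of the handles are disjoint cords on $V_1^\flat$, and $V_1$ is cyclic in each $Q_i$. Every reservoir lies in a cell, so it is contained in $Q_i$ or disjoint from $\overline{Q_i}$. By Lemma~\ref{cords}, a diffeomorphism supported in $Q_i$ moves the core of $H_i$ into $\Int B_i$ while preserving $V_1^\flat$ and fixing all the other cords. Do this for one index after another, finishing each class before starting the next.

The composition of the diffeomorphisms in one class is supported in disjoint blocks of diameter $2M\rho$. It therefore moves no point more than $2M\rho$, however many indices the class contains. So the composition $\Psi$ of all of them is a $2M^5\rho$-homeomorphism.

Before applying $\Psi$, thin the handles so much that $\Psi$ carries the whole of the $i$th handle into $\Int B_i$. The thinning takes place in disjoint sets of diameter $O(\rho)$. We have now moved $F^\flat$ by an $O(\rho)$-homeomorphism to a surface obtained from $V_1^\flat$ by attaching exactly one handle in each $B_i$. By Lemma~\ref{refill}, a homeomorphism supported in the disjoint balls $B_i$ carries this surface onto $V_1$. Each $B_i$ has diameter less than $2\rho$.

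In view of \eqref{misses}, an $O(\rho)$-homeomorphism thus moves $X_1$ off $V_1$. Composing with the homeomorphism that takes $X$ to $X_1$, and with the inverse of the one that takes $\ep V$ to $V_1$, we obtain an $O(\rho)$-homeomorphism that moves $X$ off $\ep V$. Since $\rho$ was arbitrary and $\ep\leq\rho$, Theorem~\ref{curve} is proved.

\section{Rational Approximation.}

\begin{lemma}\label{approx}
Let $X\subset\C^2$ be compact with $\dim X\leq2$, and let $\delta>0$. There are a $\delta$-homeomorphism $h$ and rational functions $f_1,f_2$, with denominators zero-free on $h(X)$, such that
$$|f_1-\bar z|<\delta\quad\text{and}\quad|f_2-\bar w|<\delta\quad\text{on }h(X).$$
\end{lemma}

\noindent{\bf Proof.} Being smooth and periodic, $V$ has a tubular neighborhood of some constant radius $2\tau$. The two periodic functions of Theorem~\ref{curve}(i) are bounded in modulus by a constant $C$ on the set of points at distance at least $\tau$ from $V$. The numbers $\tau$ and $C$ depend only on $\Theta$.

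By Theorem~\ref{curve}(ii), a $(\delta/2)$-homeomorphism moves $X$ off $\ep V$ for some $\ep$ so small that $4\tau\ep<\delta$ and $C\ep<\delta$. Follow it by a radial push in the tubular neighborhood of radius $2\tau\ep$ about $\ep V$. This gives a $\delta$-homeomorphism $h$ such that $h(X)$ is at distance at least $\tau\ep$ from $\ep V$. On $h(X)$ we then have
$$\left|\frac{\ep}{m\pi}\,\frac{\Theta_z}{\Theta}\Bigl(\frac z\ep,\frac w\ep\Bigr)-\bar z\right|\leq\frac{C\ep}{m\pi}<\delta,$$
and likewise for $\bar w$. Replace $\Theta$ by a Taylor polynomial of high degree. \qed

\noindent{\bf Proof of Theorem~\ref{compacta}.} Assume (i). We construct numbers $\delta_j>0$ and homeomorphisms $g_j$, starting with $\delta_1=\delta/2$ and the identity $g_0$. Apply Lemma~\ref{approx} to $g_{j-1}(X)$ and $\delta_j$ to get a homeomorphism $h_j$ and two rational functions, and put $g_j=h_j\circ g_{j-1}$. Then choose $\delta_{j+1}\leq\delta_j/2$ so small that both of the following hold:

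\noindent(1) On the closed $2\delta_{j+1}$-neighborhood of $g_j(X)$, the two rational functions have zero-free denominators and are within $\delta_j$ of $\bar z$ and $\bar w$.

\noindent(2) $|g_j(x)-g_j(y)|>4\delta_{j+1}$ whenever $|x|,|y|\leq j$ and $|x-y|\geq1/j$.

The maps $g_j$ converge uniformly to a map $h$ with $|h-g_j|\leq2\delta_{j+1}$ for all $j\geq0$. By (2), $h$ is injective. It moves no point more than $\delta$, so it is proper, and by invariance of domain it is a homeomorphism of $\C^2$ onto itself. By (1), the functions $\bar z$ and $\bar w$ belong to $\sR(h(X))$. The Stone--Weierstrass theorem gives (ii).

Clearly (ii) implies (iii). That (iii) implies (i) follows from the usual Morse theory of plurisubharmonic functions, as we now recall. Suppose $\sR(X)=\sC(X)$, so that $X$ is rationally convex and has a basis of Stein neighborhoods. Let $E\subset X$ be closed, and let $\Omega\supset X$ and $\Omega'\supset E$ be open.

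Choose a rational function $f$ with $|f|<1$ on $E$ and $|f|>3$ on $X\setminus\Omega'$. Choose a Stein neighborhood $U\subset\Omega$ of $X$ on which $f$ is holomorphic and such that $|f|>2$ on $U\setminus\Omega'$. Let $\lambda$ be a smooth strictly plurisubharmonic exhaustion function on $U$ with $\lambda<-1$ on $X$. For a large integer $l$, the function $\chi=\lambda+|f|^{2l}$ is negative on $E$ and greater than one on $U\setminus\Omega'$. After a small perturbation it is a Morse function with $0$ as a regular value.

For a large regular value $a$, the set $\{\chi\leq a\}$ is a neighborhood of $X$, and it is obtained from $\{\chi\leq0\}$ by attaching handles of index at most two. The third cohomology group of this pair vanishes. Such pairs are cofinal among the neighborhoods of $(X,E)$, so $\check H^3(X,E;\Z)=0$ for every closed $E\subset X$. Alexandroff's cohomological characterization of the dimension of a finite-dimensional compact metric space \cite[Chapter VIII]{HW} gives $\dim X\leq2$. \qed

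Theorem~\ref{surfaces} follows, because every compact surface embeds smoothly in $\R^4$.

\noindent{\bf Proof of Corollary~\ref{novariety}.} Let $\Sigma$ be a sphere given by Theorem~\ref{surfaces}. Suppose that $Z$ is a bounded, purely one-dimensional subvariety of $\C^2\setminus\Sigma$ and that $x\in Z$. Choose a polynomial $p$ that vanishes at $x$ and nowhere on $\Sigma$. Since $\Sigma$ is simply connected, $p$ has a holomorphic logarithm on a neighborhood $U$ of $\Sigma$. In the normalization of $Z$, take a smoothly bounded, relatively compact open set that contains the preimage of $Z\setminus U$. The integral of $dp/p$ over its boundary is zero, which contradicts the argument principle.

Next let $g$ be a nonconstant map of the closed disc as in the statement. Its image is not contained in $\Sigma$, because $\sR(\Sigma)=\sC(\Sigma)$. Choose $p$ as before, vanishing at a point of the image. Then $p\circ g$ has a zero in the disc and has winding number zero on the boundary, which is again impossible. \qed

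\section{Remarks and Open Questions.}

1. The homeomorphisms of Theorem~\ref{curve} cannot in general be diffeomorphisms. If they could, the two steps of Lemma~\ref{approx} would give no immediate contradiction, but the first step alone already does. Take $X$ to be a round two-sphere, and let $\gamma$ be a circle that links it once. For small $\ep$ the construction of Sections 5 and 6 moves $X$ slightly into the Stein domain $\C^2\setminus\ep V$. The curve $\ep V$ contains a loop close to $\gamma$, by Lemma~\ref{periodic}(b), so the image of $X$ is not homologous to zero in this domain. For a smooth sphere that is excluded by \cite{Nem}. The essentially nonsmooth ingredient of the proof is Theorem~\ref{top}.

2. The surfaces of Theorem~\ref{surfaces} are locally flat. By Theorem~\ref{compacta}, every topological knot type of compact surfaces in $\R^4$, tame or wild, has a rationally convex representative. The proof gives no modulus of continuity. Is there a rationally convex two-sphere in $\C^2$ that has finite area, or a H\"older continuous parametrization?

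3. Izzo and Stout \cite{IS} ask whether a compact surface in $\C^2$ can have a nontrivial polynomially convex hull that contains no analytic disc. Corollary~\ref{novariety} excludes only discs and varieties with boundary in $\Sigma$, and we do not know whether the hulls of our spheres contain other discs. Can a rationally convex sphere be chosen whose hull contains none?

4. Is there a polynomial version of Theorem~\ref{compacta}? That is, if $X\subset\C^2$ is compact, $\dim X\leq2$, and $\check H^2(X;\Z)=0$, must $X$ be homeomorphic to a subset of $\C^2$ on which the polynomials are dense in the continuous functions?

\end{document}
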